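\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\thethm}{\thesection.\Alph{thm}}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bP}{\overline{\mathcal P}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{A sharp bound for the number of general points on a space curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an explicit upper bound for the number of general points of $\PP^3$
that lie on a curve of degree $d$. The curve may be singular or reducible, and
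the bound is attained whenever $d$ is a square. It follows that the least degree
of a curve through $\binom{k+3}{3}-2$ general points is exactly $k^2$, for every
$k$. For $k\ge 4$ we show that the minimizing curve is unique: it is the complete
intersection of two surfaces of degree $k$. Both results come from a sharp
Clifford type inequality for rank two bundles on space curves.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the smallest curves that can be drawn through a given number
of general points in complex projective $3$-space.

By a \emph{curve} we mean a reduced closed subscheme of $\PP^3$ of pure dimension
one. Write $m(d)$ for the largest $m$ such that $m$ general points of $\PP^3$ lie
on a curve of degree $d$. The analogous number for plane curves is found by
linear algebra. In space there are many families of curves of a given degree,
and their dimensions are mostly unknown.

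A union of $d$ lines shows that $m(d)\ge 2d$. A family of the expected dimension
$4d$ cannot do better. This applies to the Brill--Noether curves, whose
interpolation problem was solved by Larson and Vogt~\cite{LV}. Complete
intersections do much better. Through $\binom{k+3}{3}-2$ general points there
passes a pencil of surfaces of degree $k$, and its base curve has degree $k^2$.
Perrin, who studied the problem in~\cite{Pe}, conjectured that \emph{these
complete intersections are optimal} (see the account in~\cite[Section 6]{Le}).

Lehmann~\cite{Le} met the same question in his theory of \emph{mobility}, which
extends the volume of divisors to cycles of higher codimension. The mobility of
the class of a line in $\PP^3$ is $\limsup 6m(d)/d^{3/2}$. He proved that it lies
between $1$ and $3.54$, and noted that Perrin's conjecture predicts the value
$1$. See Lehmann and Xiao~\cite{LX} for the role of this question in the study of
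curve classes on other varieties.

Our concern is the exact problem. We bound $m(d)$ in every degree, with no error
term. The bound determines $m(k^2)$ for all $k$, and we identify the curves that
attain it for $k\ge 4$. The statements are in Section~\ref{s-main} and the proofs
in Sections~\ref{s-rel}--\ref{s-points}. Section~\ref{s-limits} describes what
is left undecided.

The proofs rest on a sheaf on $\PP^3$, presented by the linear relations among
the sections of a vector bundle on the curve. Linear presentations of bundles on
a curve were used by Gruson, Lazarsfeld and Peskine~\cite{GLP}. Clifford type
bounds have been derived from sheaves on an ambient variety before, for instance
by Li~\cite{Li}. We also borrow the Grauert--M\"ulich argument~\cite{OSS}, the
Le Potier--Simpson way of counting sections by restriction to linear
subspaces~\cite[Section 3.3]{HL}, and the classical theory of plane sections of
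space curves~\cite{GP1,GP2,Ha,La}.

\section{Main results}\label{s-main}

Let $\varphi,\Phi:\mathbb R\to\mathbb R$ be the continuous functions that vanish
on $(-\infty,1]$, are linear between consecutive integers, and satisfy
\[
\varphi(n)=\binom n2,\qquad \Phi(n)=\binom{n+1}3\qquad (n=0,1,2,\dots).
\]

\begin{thm}\label{t-bound}
For every $d\ge 1$ we have $m(d)\le 2d+\Phi(\sqrt d-2)$. Explicitly, if
$\sqrt d=n+\theta$ with $n$ an integer and $0\le\theta<1$, then
\[
m(d)\ \le\ 2d+\binom{n-1}{3}+\theta\binom{n-1}{2}.
\]
\end{thm}

Because of the polynomial identity
\begin{equation}\label{e-id}
2x^2+\binom{x-1}{3}=\binom{x+3}{3}-2,
\end{equation}
the bound is attained when $d$ is a square. The next theorem also describes the
extremal curves.

\begin{thm}\label{t-unique}
For every integer $k\ge1$ we have $m(k^2)=\binom{k+3}{3}-2$, and no curve of
degree less than $k^2$ passes through $\binom{k+3}{3}-2$ general points. If
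$k\ge4$, exactly one curve of degree $k^2$ passes through these points, namely
the base curve of the pencil of surfaces of degree $k$ that contain them.
\end{thm}

Uniqueness fails for $k=2,3$, where a union of $k^2$ lines does equally well.

Both theorems follow from an inequality on a single curve. Let $C\subset\PP^3$
be an integral curve of degree $d$, and let $f:Y\to\PP^3$ be its normalization.
For a vector bundle $F$ on $Y$ we write $F(j)=F\otimes f^*\cO(j)$. Put
$k=\sqrt d$, which need not be an integer, and consider the following condition.
\begin{enumerate}
\item[$(*)$] Every surface containing $C$ has degree at least $k$, and every
effective divisor $D$ with $\mult_CD\ge2$ has degree at least $2k$.
\end{enumerate}

\begin{thm}\label{t-bundle}
Suppose that $d\ge4$ and that $C$ satisfies $(*)$. Let $E$ be a rank two bundle
on $Y$ with $\det E=\omega_Y(4)$. Assume that every quotient line bundle $Q$ of
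$E$ has $h^0(Q)\ge 2d+\Phi(k-2)$. Then
\[
h^0(E)\le 4d+2\Phi(k-2).
\]
If equality holds and $k\ge4$ is an integer, then $C$ is a complete intersection
of two surfaces of degree $k$.
\end{thm}

Theorem~\ref{t-bundle} is proved in Section~\ref{s-bundle}, and
Theorems~\ref{t-bound} and~\ref{t-unique} in Section~\ref{s-points}.

\subsection{Applications to the minimal degree}

Write $d(N)$ for the least degree of a curve through $N$ general points. We can
locate the first $N$ for which some curve does better than a union of lines.

\begin{cor}\label{c-small}
We have $m(d)=2d$ for $d\le15$ and $m(d)=2d+1$ for $16\le d\le18$. Hence
$d(N)=\lceil N/2\rceil$ for $N\le32$, while $d(33)=16$.
\end{cor}

We also find $d(N)$ on intervals of unbounded length.

\begin{cor}\label{c-interval}
If $k\ge4$ is an integer and
\[
\binom{k+3}{3}-4-\frac{(k-2)(k-3)}{4k}\ \le\ N\ \le\ \binom{k+3}{3}-2,
\]
then $d(N)=k^2$.
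\end{cor}

The proofs are in Section~\ref{ss-end}. Since $m(d)$ is increasing,
Theorem~\ref{t-unique} also gives $m(d)=d^{3/2}/6+O(d)$, so the class of a line
has mobility $1$.

\section{Linear relations among sections}\label{s-rel}

The functions $\varphi$ and $\Phi$ are convex and nondecreasing, and they
increase strictly on $[1,\infty)$. With $x_+=\max(x,0)$ they satisfy
\begin{equation}\label{e-diff}
\varphi(x+1)-\varphi(x)=x_+,\qquad \Phi(x)=\sum_{i\ge0}\varphi(x-i).
\end{equation}
Binomial coefficients with a real upper entry denote the usual polynomials. For
$x\ge0$ we have $\binom x2\le\varphi(x)\le\binom x2+\frac18$ and
$\binom{x+1}3\le\Phi(x)$. For $i\ge0$ the functions $\varphi(x-i)$ and
$\Phi(x-i)$ are convex and vanish at $x=0$, so they are superadditive on
$[0,\infty)$.

Let $\cF$ be a torsion free sheaf on $\PP^3$ whose restriction to a general line
is $\bigoplus_\alpha\cO(r_\alpha-2)$, and let $H$ be a general plane. Summing
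the restriction sequences over all negative twists gives
\begin{equation}\label{e-LPS}
h^0(\cF|_H(-i))\le\sum_\alpha\varphi(r_\alpha-i),\qquad
h^0(\cF(-i))\le\sum_\alpha\Phi(r_\alpha-i).
\end{equation}

Let $C$, $Y$ and $f$ be as in Section~\ref{s-main}. For a vector bundle $F$ on
$Y$ put $F^\dagger=F^\vee\otimes\omega_Y$ and
\[
a_F(j)=h^0(F(j))-h^0(F(j-1)),\qquad e(F)=a_F(1)-a_F(0).
\]
By Riemann--Roch and Serre duality,
\begin{equation}\label{e-RR}
a_F(j)+a_{F^\dagger}(1-j)=d\cdot\rk F,\qquad e(F^\dagger)=e(F).
\end{equation}
The annihilator in $F^\dagger$ of a subbundle $F'\subset F$ is denoted by
$F'^{\perp}$.

Let $V=H^0(\cO_{\PP^3}(1))$ and $A=H^0(F)$, and let $K$ be the kernel of
$A\otimes V\to H^0(F(1))$. Define sheaves $\cG$ and $\cP$ on $\PP^3$ by the exact
sequence
\begin{equation}\label{e-pres}
0\to\cG\to K\otimes\cO(-1)\to A\otimes\cO\to\cP\to0,
\end{equation}
and let $\cJ$ be the image of the middle map. Evaluation induces a map
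$\pi:\cP\to f_*F$. We attach the following objects to $F$.
\begin{itemize}
\item $\cT$ is the torsion subsheaf of $\cP$, and $\cT_0\subset\cT$ is the
largest subsheaf with support of dimension at most one. We put $\bP=\cP/\cT$.
\item $F_0\subset F_1\subset F$ are the subbundles that agree with $\pi(\cT_0)$
and $\pi(\cT)$ at the generic point $\eta$ of $C$.
\item $D$ is the divisorial part of the support of $\cT$, counted with lengths,
and $\delta=\deg D$.
\item On a general line $\ell$ we write $\bP|_\ell=\bigoplus\cO(p_\alpha-2)$ and
$\cG|_\ell=\bigoplus\cO(-q_\beta-2)$. Since $\bP$ is globally generated, every
$p_\alpha$ is at least $2$. We put $p=\sum p_\alpha$ and $q=\sum(q_\beta)_+$.
\end{itemize}

\begin{prop}\label{p-rel}
With this notation the following hold.
\begin{enumerate}
\item[1)] $\delta+p+q\le e(F)$. In particular $e(F)\ge0$.
\item[2)] For $i\ge0$ the natural map $H^0(F(-i))\to H^0((F/F_1)(-i))$ is the
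composite of a linear map $\lambda_i:H^0(F(-i))\to H^0(\bP(-i))$ with the map
induced by $\pi$. Consequently
$h^0(F(-i))\le h^0(F_1(-i))+\Phi(p-i)$.
\item[3)] For $i\ge0$ we have
$h^0(F^\dagger(-i))\le h^0(F_0^\perp(-i))+\Phi(q-i)$.
\item[4)] $(F^\dagger)_1\subset F_0^\perp$.
\item[5)] $\mult_CD\ge\rk(F_1/F_0)$.
\end{enumerate}
\end{prop}

Thus $e(F)$ controls three things at once. The number $p$ limits the sections of
$F$, the number $q$ limits the sections of $F^\dagger$, and $\delta$ is the
degree of a surface that contains $C$ unless $F_0=F_1$.

\begin{proof}
1) Let $\ell=\{x=y=0\}$ be a general line. It misses $C$, the
sequence~\eqref{e-pres} remains exact on it, and the torsion of $\cP|_\ell$ has
length $\delta$. Twist the restricted sequence by $\cO(1)$. Since
$H^1(\cJ|_\ell(1))=0$, the cokernel of $K\to A\otimes H^0(\cO_\ell(1))$ has
dimension
\[
h^0(\cP|_\ell(1))+h^1(\cG|_\ell(1))=\delta+p+q .
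\]
This cokernel is $VA/(xA+yA)$, which is a subspace of $H^0(F(1))/(xA+yA)$. By
the base point free pencil trick, $\dim(xA+yA)=2h^0(F)-h^0(F(-1))$. So the
larger space has dimension $e(F)$.

\smallskip
2) Let $v\in H^0(F(-i))$. Send each form $g$ of degree $i$ to $gv\in A$. This
carries the linear syzygies among the forms of degree $i$ into $K$. The $i$-th
power of the irrelevant ideal is presented by its linear syzygies, and its sheaf
is $\cO$. We therefore get a map $\cO\to\cP(-i)$ which depends linearly on $v$
and which $\pi$ sends to $v$. Let $\lambda_i(v)$ be its image in $H^0(\bP(-i))$.
The inequality follows from~\eqref{e-LPS} and superadditivity.

\smallskip
3) By~\eqref{e-pres}, for every integer $t$ we have
\[
H^1(\cP(-t))\cong H^2(\cJ(-t))\hookrightarrow H^3(\cG(-t)).
\]
The inclusion is bijective for $t\le2$, because then $H^3(\cO(-1-t))=0$.
Dualize this map and the map induced by $\pi$. We obtain
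\[
H^0(F^\dagger(t))\xrightarrow{\ \rho_t\ }H^1(\cP(-t))^*
\xleftarrow{\ \gamma_t\ }H^0(\cG^\vee(t-4)).
\]
Both families of maps commute with multiplication by forms, and $\gamma_t$ is
bijective for $t\le2$.

The map $\cT_0\to f_*F_0$ has cokernel of finite length, and its kernel is
supported in dimension at most one. Hence $H^1(\cT_0(-t))\to H^1(F_0(-t))$ is
surjective. A section in $\ker\rho_t$ therefore defines the zero functional on
$H^1(F_0(-t))$. By Serre duality on $Y$,
\begin{equation}\label{e-ker}
\ker\rho_t\subset H^0(F_0^\perp(t)).
\end{equation}
Now take $t=-i$. The sheaf $\cG^\vee(-4)$ restricts to
$\bigoplus\cO(q_\beta-2)$ on a general line, so the target of $\rho_{-i}$ has
dimension at most $\Phi(q-i)$.

\smallskip
4) We mark with a dagger the objects attached to $F^\dagger$. The map
$\gamma_0^{-1}\rho_0$ defines $\psi:A^\dagger\otimes\cO\to\cG^\vee(-4)$. As
$\gamma_1$ is injective, $\psi$ kills the relations $K^\dagger$, so it factors
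through $\cP^\dagger$. Its target is torsion free, so it kills $\cT^\dagger$.

For $t\gg0$ the sheaf $\cT^\dagger(t)$ is generated by sections represented by
sums $\sum g_\nu\otimes w_\nu$, where $\deg g_\nu=t$ and $w_\nu\in A^\dagger$.
For such a sum, $\sum g_\nu\psi(w_\nu)=0$. Applying $\gamma_t$ gives
$\rho_t(\sum g_\nu w_\nu)=0$, and the claim follows from~\eqref{e-ker}.

\smallskip
5) The ring $\cO_{\PP^3,\eta}$ is regular of dimension two. If
$M=(\cT/\cT_0)_\eta$ is nonzero, it is a torsion module of depth one. Its
minimal presentation is then a square matrix, of size $r$ say, with entries in
the maximal ideal. The determinant is a local equation of $D$, so
$\mult_CD\ge r$. Finally $r\ge\rk(F_1/F_0)$, because $M$ maps onto the generic
fibre of $F_1/F_0$.
\end{proof}

\subsection{Surfaces containing the curve}

We need a Halphen type estimate that is valid for real $k$. Let $\Gamma$ be a
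general plane section of the integral curve $C$, and let $\sigma$ be the least
degree of a plane curve through $\Gamma$. Put $\tau_i=h^1(\PP^2,\cI_\Gamma(i))$
and $c_i=\tau_{i-1}-\tau_i$. Then $\tau_{-1}=d$ and
\[
h^0(\cI_\Gamma(i))=\binom{i+2}{2}-d+\tau_i\qquad(i\ge0).
\]
We use two classical facts.
\begin{itemize}
\item \emph{Decreasing type}~\cite{GP1,Ha}. We have $c_i=i+1$ for
$0\le i<\sigma$, and $c_i\le c_{i-1}$ for $i\ge\sigma$. If $0<c_i<c_{i-1}$, then
$c_{i+1}<c_i$. In particular $\tau_i\le\binom{c_i}2$ whenever $i\ge\sigma$ and
$c_i<\sigma$.
\item \emph{Laudal's lemma}~\cite{La,GP2}. If $d>\sigma^2+1$, then $C$ lies on a
surface of degree $\sigma$.
\end{itemize}

\begin{lem}\label{l-halphen}
Suppose that $d\ge4$ and that $C$ lies on no surface of degree less than
$k=\sqrt d$. Let $t$ be an integer.
\begin{enumerate}
\item[1)] If $t\le2k-2$, then $h^0(\cI_C(t))\le2\Phi(t-k+2)$.
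\item[2)] If $k\le t<2k$, then $h^0(\cI_C(t))\le2\binom{t-k+3}{3}+\frac18$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $s=\lceil k\rceil$. Let $b(x)=\binom x2$ for $x\ge1$ and $b(x)=0$ for
$x\le1$. We claim that
\begin{equation}\label{e-tau}
\tau_i\le b(2k-1-i)\qquad\text{for all } i\ge s-1 .
\end{equation}
Consider $i=s-1$ first, and note that $2k-s\ge1$. If $\sigma\ge s$, then
\[
\tau_{s-1}=k^2-\binom{s+1}2=\binom{2k-s}{2}-(s-k)^2-(s-k)\le b(2k-s).
\]
If $\sigma<s$, then $\sigma<k$, and Laudal's lemma forces $d=\sigma^2+1$ and
$s=\sigma+1$. Here $c_\sigma=\sigma$, since otherwise
$d\le\binom{\sigma+1}2+\binom\sigma2=\sigma^2$. Therefore
$\tau_{s-1}=\binom{\sigma-1}2\le b(2k-s)$. In both cases $\sigma>k-1$.

Now let $i\ge s$ and $x=2k-1-i$, so that $x\le k-1$. Assume that
$\tau_{i-1}\le b(x+1)$. If $x<1$, then $\tau_{i-1}<1$ and so $\tau_i=0$. If
$x\ge1$ and $c_i\ge x$, then $\tau_i\le b(x+1)-x=b(x)$. If $x\ge1$ and $c_i<x$,
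then $i\ge\sigma$ and $c_i<\sigma$, so $\tau_i\le\binom{c_i}2\le b(x)$. This
proves~\eqref{e-tau}.

Next we use the identity
\[
\binom{i+2}2-k^2+\binom{2k-1-i}{2}=2\binom{i-k+2}{2}.
\]
We have $b(x)\le\binom x2$ except when $0<x<1$, where the excess is at most
$\frac18$. So $h^0(\cI_\Gamma(i))\le2\binom{i-k+2}2$ for $s\le i<2k$, except
that we must add $\frac18$ if $2k-2<i<2k-1$. As $h^0(\cI_C(s-1))=0$, we have
$h^0(\cI_C(t))\le\sum_{i=s}^th^0(\cI_\Gamma(i))$. Both statements follow by
summation.
\end{proof}

\subsection{Bundles of rank one and two}

In this subsection $d\ge4$ and $C$ satisfies $(*)$. By
Proposition~\ref{p-rel}(5),
\begin{equation}\label{e-delta}
\delta\ge k\cdot\rk(F_1/F_0)\qquad\text{whenever } \rk F\le2 .
\end{equation}

\begin{lem}\label{l-one}
Let $F$ be a line bundle with $e=e(F)<k$. Then $a_F(0)\le\varphi(e)$ or
$d-a_F(1)\le\varphi(e)$.
\end{lem}

\begin{proof}
By~\eqref{e-RR}, replacing $F$ by $F^\dagger$ interchanges the two alternatives.
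By Proposition~\ref{p-rel}(4) we may therefore assume that $F_0=0$. Since
$\delta\le e<k$, we get $F_1=0$ from~\eqref{e-delta}.

Let $H=\{x=0\}$ be a general plane. If $v\in H^0(F)$ and $\lambda_0(v)$ vanishes
on $H$, then $\lambda_0(v)=xw$ for some $w\in H^0(\bP(-1))$. Applying $\pi$
gives $v\in xH^0(F(-1))$. Thus
$a_F(0)\le h^0(\bP|_H)\le\varphi(p)\le\varphi(e)$.
\end{proof}

\begin{prop}\label{p-two}
Let $F$ be a rank two bundle with $e=e(F)<2k$. Then one of the following holds
for $G=F$ or for $G=F^\dagger$.
\begin{enumerate}
\item[a)] $h^0(G(-i))\le2\Phi(e/2-i)$ for all $i\ge0$.
\item[b)] There is a line subbundle $L\subset G$ such that
$h^0(G(-i))\le h^0(L(-i))+\Phi(e/2-i)$ for all $i\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
The statement is symmetric in $F$ and $F^\dagger$. By
Proposition~\ref{p-rel}(4) we may assume that $F_0\ne F$.

\smallskip
\emph{Step 1. The case $F_1\neq0$.} Suppose first that $F_0$ is a line bundle.
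If $q\le e/2$, then Proposition~\ref{p-rel}(3) gives b) with $G=F^\dagger$ and
$L=F_0^\perp$. If $q>e/2$, then $\delta+p<e/2<k$. So $F_1=F_0$
by~\eqref{e-delta}, and Proposition~\ref{p-rel}(2) gives b) with $G=F$ and
$L=F_1$.

Suppose next that $F_0=0$. As $\delta<2k$, inequality~\eqref{e-delta} shows that
$F_1$ is a line bundle and that $\delta\ge k>e/2$. Then $p<e/2$, and again b)
holds with $G=F$ and $L=F_1$.

\smallskip
In the remaining steps $F_1=0$ and we take $G=F$. Now $\pi$ is defined on $\bP$
and is a left inverse of each $\lambda_i$. If $\bP=0$, then $F$ has no sections
and a) holds. Otherwise order the numbers $p_\alpha$ so that
$p_1\ge p_2\ge\cdots$, and put $p'=p-p_1$.

By convexity, $\Phi(x-i)\le\frac{2x}{p}\Phi(p/2-i)$ for $0\le x\le p/2$. Hence
\begin{equation}\label{e-maj}
\sum_\nu\Phi(x_\nu-i)\le2\Phi(p/2-i)\qquad
\text{if } 0\le x_\nu\le p/2 \text{ and } \sum_\nu x_\nu\le p .
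\end{equation}

\emph{Step 2. The case $2p_1\le p+1$.} If $2p_1\le p$, then a) follows
from~\eqref{e-LPS} and~\eqref{e-maj}. If $2p_1=p+1$, then
\[
h^0(\bP(-i))\le\Phi\Big(\frac{p+1}2-i\Big)+\Phi\Big(\frac{p-1}2-i\Big)
=2\Phi(p/2-i),
\]
because $\Phi$ is linear between consecutive integers. So a) holds here too.

\smallskip
\emph{Step 3. The case $2p_1\ge p+2$.} Now $p'<p/2$, and $p_1\ge p_\alpha+2$ for
all $\alpha\ge2$. The Grauert--M\"ulich argument produces a saturated rank one
subsheaf $\cR\subset\bP$ which restricts to the summand $\cO(p_1-2)$ on a general
line. We recall it. The top summands form a line subbundle of the pullback of
$\bP$ to a dense open subset of the flag variety $\{(x,\ell):x\in\ell\}$. The
relative tangent bundle of the flag variety over $\PP^3$ restricts to
$\cO(-1)^{2}$ on each line. So the derivative of this subbundle along the fibres
over $\PP^3$ restricts on a general line to a map
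\[
\cO(p_1-3)^{2}\to\bigoplus_{\alpha\ge2}\cO(p_\alpha-2).
\]
Every such map is zero. The subbundle therefore descends to a dense open subset
of $\PP^3$, and $\cR$ is its saturation in $\bP$.

The quotient $\bP/\cR$ is torsion free, so $h^0((\bP/\cR)(-i))\le\Phi(p'-i)$.
Write $\cR=\cI_B(p_1-2)$, where $B$ is a subscheme of dimension at most one.

If $C\not\subset B$, then $\cR$ is free at $\eta$. Hence $\pi$ maps $\cR$ into
$f_*L$ for some line subbundle $L\subset F$. A section $v$ of $F(-i)$ with
$\lambda_i(v)\in H^0(\cR(-i))$ is then a section of $L(-i)$. This gives b).

If $C\subset B$, we apply Lemma~\ref{l-halphen}(1), which is allowed because
$p_1<2k$. It gives
\[
h^0(\bP(-i))\le h^0(\cI_C(p_1-2-i))+\Phi(p'-i)\le2\Phi(p_1-k-i)+\Phi(p'-i).
\]
Since $(p_1-k)_+\le p_1/2$, the three numbers $(p_1-k)_+$, $(p_1-k)_+$ and $p'$
satisfy the conditions of~\eqref{e-maj}. This gives a).
\end{proof}

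\section{Proof of the inequality for rank two bundles}\label{s-bundle}

We now prove Theorem~\ref{t-bundle}. The idea is to compare the twists of $E$,
one by one, with those of the normal bundle $\cO(k)^2$ of a complete
intersection. Put
\[
\kappa_j=k+j+2 .
\]
On the complete intersection, $h^0(\cO(k+j))=\Phi(\kappa_j)$ for $j<0$.

\begin{proof}[Proof of Theorem~\ref{t-bundle}]
The first step bounds the line subbundles of $E$. The second proves the
inequality, and the third treats the case of equality.

\smallskip
\emph{Step 1. Every line subbundle $L\subset E$ satisfies}
\begin{equation}\label{e-sub}
h^0(L(n))\le\Phi(\kappa_n)\qquad\text{for all } n\le-4 .
\end{equation}
Suppose that this fails for some $L$. The sequence $u(j)=a_L(j)$ is
nondecreasing, with values between $0$ and $d$. We compare it with
\[
U(j)=\begin{cases}\varphi(k+j+2)&\text{if } j\le-2,\\
d-\varphi(k-j-1)&\text{if } j\ge-1.\end{cases}
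\]
By~\eqref{e-diff} there is $j_0\le-4$ with $u(j_0)>U(j_0)$.

For a given $j$ put $x=k-|j+2|$. From~\eqref{e-diff} and
$0\le d-2\varphi(k)\le k$ we get
\begin{equation}\label{e-U}
U(j+1)-U(j)\le x_+,\qquad U(j)\ge\varphi(x),\qquad d-U(j+1)\ge\varphi(x).
\end{equation}
We claim that if $u(j)>U(j)$, then $u(j+1)>U(j+1)$ or $u(j+1)=d$. Suppose not,
and let $e=u(j+1)-u(j)$. By~\eqref{e-U} we have $0\le e<x\le k$. So
Lemma~\ref{l-one} applies to $L(j)$, and gives $u(j)\le\varphi(e)$ or
$d-u(j+1)\le\varphi(e)$. The first is impossible, since $u(j)>\varphi(x)$. The
second gives $\varphi(e)\ge\max(1,\varphi(x))$. This is impossible too, since
$e<x$ and $\varphi$ increases strictly where it is positive. The claim follows.

Hence $u(j)\ge U(j)$ for all $j\ge-3$, and the inequality is strict for $j=-3$.
The quotient $Q=E/L$ equals $L^\dagger(4)$, so $a_Q(j)=d-u(-3-j)$
by~\eqref{e-RR}. Therefore
\begin{align*}
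h^0(Q)=\sum_{j\ge-3}(d-u(j))&<\sum_{j\ge-3}(d-U(j))\\
&=2d-\varphi(k-1)-\varphi(k)+\Phi(k)=2d+\Phi(k-2).
\end{align*}
This contradicts the hypothesis, and~\eqref{e-sub} is proved.

\smallskip
\emph{Step 2. The inequality.} We have $E(j)^\dagger=E(-4-j)$ and $\chi(E)=4d$.
Thus $h^0(E)=4d+h^0(E(-4))$, and we must prove that
\begin{equation}\label{e-goal}
h^0(E(-4))\le2\Phi(\kappa_{-4}).
\end{equation}
Write $a(t)=a_E(t)$ and $e_t=e(E(t))=a(t+1)-a(t)$. Let $j$ be the largest
integer $\le-2$ with $e_j<2\kappa_j$. If there is none, put $j=-\infty$. We
claim that
\begin{equation}\label{e-a}
a(t)\le2\varphi(\kappa_t)\qquad\text{for } j<t\le-2 .
\end{equation}
By~\eqref{e-RR} we have $a(-2)+a(-1)=2d$. So if $j<-2$, then
\[
a(-2)=d-\tfrac12e_{-2}\le k^2-k\le2\varphi(k).
\]
For $j<t<-2$, descending induction gives
\[
a(t)=a(t+1)-e_t\le2\varphi(\kappa_t+1)-2(\kappa_t)_+=2\varphi(\kappa_t).
\]
This proves~\eqref{e-a}. If $j=-\infty$, summing over $t\le-4$
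gives~\eqref{e-goal}.

Suppose that $j$ is finite. Then $e_j<2k$, so Proposition~\ref{p-two} applies to
$F=E(j)$. The resulting bundle $G$ is $E(j')$ with $j'=j$ or $j'=-4-j$. In both
cases $j'\ge j$. Put $n=\min(j,-4)$ and $i=j'-n\ge0$. Then $G(-i)=E(n)$ and
$e_j/2-i<\kappa_n$. In case a) of the proposition, and by~\eqref{e-sub} also in
case b), we obtain
\begin{equation}\label{e-n}
h^0(E(n))\le2\Phi(\kappa_n),\qquad\text{with strict inequality if }\kappa_n>1.
\end{equation}
Adding the inequalities~\eqref{e-a} for $n<t\le-4$ gives~\eqref{e-goal}.

\smallskip
\emph{Step 3. The case of equality.} Let $k\ge4$ be an integer, and suppose that
\eqref{e-goal} is an equality. Then so is every inequality that we summed to
obtain it. If $j$ is finite, \eqref{e-n} forces $\kappa_n\le1$, that is, $n<-k$.
So whether or not $j$ is finite, \eqref{e-a} is an equality for $t=-k$. Hence
$h^0(E(-k))\ge2\varphi(2)=2$.

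By~\eqref{e-sub}, a line subbundle of $E(-k)$ has at most $\Phi(2)=1$
independent section. So two independent sections of $E(-k)$ have a nonzero wedge
product in $H^0(\omega_Y(4-2k))$. Since $f_*\omega_Y\subset\omega_C$, it follows
that $H^1(\cO_C(2k-4))\ne0$.

The speciality theorem of Gruson and Peskine~\cite{GP1} says the following. If
an integral curve $C$ of degree $d$ lies on no surface of degree less than $s$,
and $H^1(\cO_C(t))\neq0$, then $t\le s+d/s-4$. Equality holds only for a
complete intersection of surfaces of degrees $s$ and $d/s$. Taking $s=k$ and
$t=2k-4$ finishes the proof.
\end{proof}

\section{Curves through general points}\label{s-points}

\subsection{Families of integral curves}

Let $Z$ be an irreducible locally closed subvariety of the Hilbert scheme of
$\PP^3$ whose members are integral curves of degree $d$. Let $\mathcal C\to Z$
be the universal curve. We say that $Z$ \emph{passes through $m$ general points}
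if the $m$-fold fibre product of $\mathcal C$ over $Z$ dominates $(\PP^3)^m$.
This implies $\dim Z\ge2m$. The fibre product is irreducible, so the property
is kept when $Z$ is replaced by a dense open subset.

\begin{prop}\label{p-family}
Suppose that $Z$ passes through $m$ general points, and put $k=\sqrt d$. Then
$m\le2d+\Phi(k-2)$. If equality holds and $k\ge4$ is an integer, then the
general member of $Z$ is a complete intersection of two surfaces of degree $k$.
\end{prop}

\begin{proof}
An integral curve of degree at most $3$ is a line, a plane conic or cubic, or a
twisted cubic. These pass through at most $2$, $3$ and $6$ general points
respectively. So we may assume that $d\ge4$ and that
\begin{equation}\label{e-many}
m\ge2d+\Phi(k-2).
\end{equation}
By~\eqref{e-id}, this implies $m\ge\binom{k+3}3-2$. Let $C$ be a general member
of $Z$. The first two steps show that $C$ satisfies $(*)$.

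\smallskip
\emph{Step 1.} Suppose that $C$ lies on a surface of degree $s<k$. Then so do
$m$ general points. As $d\ge s^2+1$, we get
\[
m\le\binom{s+3}3-1=2s^2+\binom{s-1}3+1<2d+\Phi(k-2),
\]
which contradicts~\eqref{e-many}.

\smallskip
\emph{Step 2.} Suppose that an effective divisor of degree less than $2k$ has
multiplicity at least two along $C$. By Step 1, exactly one of its components
contains $C$, and this component has coefficient one. So $C$ lies in the
singular locus of an integral surface of some degree $t$ with $k\le t<2k$. After
shrinking $Z$ we may take the same $t$ for all members. A general plane section
of the surface is an integral curve with at least $d$ singular points. Hence
$t^2/4<d\le\binom{t-1}2$, which forces $t\ge6$ and $k>3$.

Consider the pairs $(C,[g])$, where $C\in Z$ and $g$ is an irreducible form of
degree $t$ that is singular along $C$. Choose a smooth irreducible variety $W$
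of such pairs which dominates $Z$. The projection $(C,[g])\mapsto[g]$ has finite
fibres, so its differential is injective at a general point of $W$.

Take an analytic arc $(C_\epsilon,[g_\epsilon])$ through this point. Every
smooth point $y_0$ of $C=C_0$ extends to an arc of points
$y_\epsilon\in C_\epsilon$. Differentiate $g_\epsilon(y_\epsilon)=0$ at
$\epsilon=0$. Since $g_0$ is singular at $y_0$, we get $\dot g(y_0)=0$. So the
tangent space of $W$ embeds in $H^0(\cI_C(t))/\langle g_0\rangle$. By
Lemma~\ref{l-halphen}(2),
\begin{equation}\label{e-sing}
2m\le\dim W\le2\binom{t-k+3}{3}-\frac78 .
\end{equation}
The positive integer $4d-t^2$ is congruent to $0$ or $3$ modulo $4$. Therefore
\[
2k-t=\frac{4d-t^2}{2k+t}>\frac3{4k}.
\]
The derivative of $\binom{x+3}3$ is $\frac12\big((x+2)^2-\frac13\big)$. This is
positive for $x\ge0$. It is at least $3k$ for $x\ge k-\frac14$, because
$(k+\frac74)^2\ge7k$. Hence $\binom{t-k+3}3\le\binom{k+3}3-\frac94$. Now
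\eqref{e-sing} gives $m<\binom{k+3}3-2$, a contradiction.

\smallskip
\emph{Step 3.} Shrink $Z$ so that it is smooth and the normalization of
$\mathcal C$ is smooth over it. The fibre over $C$ is then the normalization
$f:Y\to\PP^3$ of $C$. Let $\cN$ be the quotient of $f^*T_{\PP^3}/T_Y$ by its
torsion. It is a rank two bundle with $\det\cN=\omega_Y(4)\otimes\cO_Y(-R)$,
where $R$ is the ramification divisor of $f$.

Each tangent vector to $Z$ at $C$ gives a section of $\cN$. Let
$y_1,\dots,y_m\in Y$ be general. By generic smoothness, the map to $(\PP^3)^m$
has surjective differential at $(C,y_1,\dots,y_m)$. So the evaluation map
$H^0(\cN)\to\bigoplus_\nu\cN|_{y_\nu}$ is surjective.

By elementary modifications at the points of $R$, enlarge $\cN$ to a rank two
bundle $E$ with $\det E=\omega_Y(4)$ which agrees with $\cN$ away from $R$. The
map $H^0(E)\to\bigoplus_\nu E|_{y_\nu}$ is still surjective. Thus $h^0(E)\ge2m$,
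and $h^0(Q)\ge m$ for every quotient line bundle $Q$ of $E$.
By~\eqref{e-many}, Theorem~\ref{t-bundle} applies and gives
\[
2m\le h^0(E)\le4d+2\Phi(k-2)\le2m .
\]
So equality holds throughout. This proves the first statement, and the second
follows from the last part of Theorem~\ref{t-bundle}.
\end{proof}

\subsection{Proofs of Theorems~\ref{t-bound} and~\ref{t-unique} and of the
corollaries}\label{ss-end}

\begin{proof}[Proof of Theorem~\ref{t-bound}]
Suppose that $m$ general points lie on a curve of degree $d$. Assign each point
to a component that contains it. There are finitely many ways to do this, and
the integral curves of degree at most $d$ form finitely many families. So there
are families $Z_1,\dots,Z_r$ of integral curves, of degrees $d_1,\dots,d_r$, such
that $Z_\nu$ passes through $m_\nu$ general points, $\sum d_\nu=d$ and
$\sum m_\nu=m$. By Proposition~\ref{p-family},
\[
m\le2d+\sum_\nu\Phi(\sqrt{d_\nu}-2).
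\]
The function $\Phi(x-2)/x^2$ vanishes for $0<x\le3$ and increases strictly for
$x\ge3$. Indeed, on an interval $(n,n+1)$ with $n\ge3$ we have
\[
x\,\Phi'(x-2)\ge n\binom{n-1}2=3\binom n3>2\Phi(x-2).
\]
Hence $\sum_\nu\Phi(\sqrt{d_\nu}-2)\le\Phi(\sqrt d-2)$, which proves the
theorem. Note that this last inequality is strict if $r\ge2$ and $d>9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-unique}]
Put $N=\binom{k+3}3-2$. The forms of degree $k$ restrict to a space of dimension
$N$ on a smooth complete intersection of type $(k,k)$. So $N$ general points of
that curve lie on exactly a pencil of surfaces of degree $k$, and the base locus
of the pencil is a smooth curve. This is an open condition, so it holds for $N$
general points of $\PP^3$. Thus $m(k^2)\ge N$. Theorem~\ref{t-bound}
and~\eqref{e-id} give $m(k^2)\le N$, and $m(d)<N$ for $d<k^2$.

Let $k\ge4$. By the last sentence of the previous proof, no reducible curve of
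degree $k^2$ passes through $N$ general points. The integral curves of degree
$k^2$ that are not complete intersections of type $(k,k)$ form a constructible
set. Split it into finitely many irreducible locally closed families. By
Proposition~\ref{p-family}, none of them passes through $N$ general points. So a
curve of degree $k^2$ through the points is cut out by two surfaces of degree
$k$. These surfaces belong to the pencil, and the curve is its base locus.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-small}]
We have $\Phi(\sqrt d-2)<1$ for $d\le15$, and $\Phi(\sqrt d-2)<2$ for $d\le18$.
This gives the upper bounds. They are attained by unions of lines when $d\le15$.
When $16\le d\le 18$ they are attained by a complete intersection of two
quartics together with $d-16$ lines.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-interval}]
The function $\Phi(x-2)$ has slope $\binom{k-2}2$ on $[k-1,k]$, and
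$k-\sqrt{k^2-1}>\frac1{2k}$. So Theorem~\ref{t-bound} gives
\[
m(k^2-1)<\binom{k+3}3-4-\frac{(k-2)(k-3)}{4k}\le N\le m(k^2).\qedhere
\]
\end{proof}

\section{The limits of the method}\label{s-limits}

We do not determine $m(d)$ for every $d$. Write $\sqrt d=n+\theta$ as in
Theorem~\ref{t-bound}. Adding lines to a complete intersection of type $(n,n)$
gives the lower bound in
\[
0\ \le\ m(d)-2d-\binom{n-1}3\ \le\ \theta\binom{n-1}2 .
\]
The first degree in which these inequalities leave a choice is $d=19$, where
$m(19)$ is $39$ or $40$.

Condition $(*)$ cannot be dropped from Theorem~\ref{t-bundle}. On a smooth plane
curve of odd degree $d$, the bundle $E=\cO(\frac{d+1}2)^{2}$ has determinant
$\omega(4)$. This bundle and all its quotient line bundles have more than $d^2/8$
independent sections, which is far above the bound when $d$ is large.

Finally, characteristic zero enters through generic smoothness, the
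Grauert--M\"ulich argument and the results on plane sections. We make no claim
in positive characteristic.

\begin{thebibliography}{OSS}

\bibitem[GLP]{GLP} L.~Gruson, R.~Lazarsfeld and C.~Peskine, \emph{On a theorem of
Castelnuovo, and the equations defining space curves}, Invent. Math. \textbf{72}
(1983), 491--506.

\bibitem[GP1]{GP1} L.~Gruson and C.~Peskine, \emph{Genre des courbes de l'espace
projectif}, Algebraic Geometry (Troms\o, 1977), Lecture Notes in Math.
\textbf{687}, Springer, 1978, 31--59.

\bibitem[GP2]{GP2} L.~Gruson and C.~Peskine, \emph{Section plane d'une courbe
gauche: postulation}, Enumerative Geometry and Classical Algebraic Geometry,
Progr. Math. \textbf{24}, Birkh\"auser, 1982, 33--35.

\bibitem[Ha]{Ha} J.~Harris, \emph{The genus of space curves}, Math. Ann.
\textbf{249} (1980), 191--204.

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The Geometry of Moduli Spaces
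of Sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[LV]{LV} E.~Larson and I.~Vogt, \emph{Interpolation for Brill--Noether
curves}, Forum Math. Pi \textbf{11} (2023), e25.

\bibitem[La]{La} O.~A.~Laudal, \emph{A generalized trisecant lemma}, Algebraic
Geometry (Troms\o, 1977), Lecture Notes in Math. \textbf{687}, Springer, 1978,
112--149.

\bibitem[Le]{Le} B.~Lehmann, \emph{Volume-type functions for numerical cycle
classes}, Duke Math. J. \textbf{165} (2016); arXiv:1601.03276.

\bibitem[LX]{LX} B.~Lehmann and J.~Xiao, \emph{Positivity functions for curves on
algebraic varieties}, arXiv:1607.05337.

\bibitem[Li]{Li} C.~Li, \emph{On stability conditions for the quintic threefold},
arXiv:1810.03434.

\bibitem[OSS]{OSS} C.~Okonek, M.~Schneider and H.~Spindler, \emph{Vector Bundles
on Complex Projective Spaces}, Progr. Math. \textbf{3}, Birkh\"auser, 1980.

\bibitem[Pe]{Pe} D.~Perrin, \emph{Courbes passant par $m$ points g\'en\'eraux de
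$\PP^3$}, M\'em. Soc. Math. France \textbf{28--29} (1987).

\end{thebibliography}

\end{document}
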